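\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Qf}{\mathcal Q}
\newcommand{\Vm}{\mathsf V}
\newcommand{\Lg}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}

\title[Polycrystals from particle systems]{Polycrystals and the Read--Shockley formula from particle systems with elastic interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles in two and three dimensions whose short-range interaction favours a Bravais lattice and allows elastic deformations. There is no reference configuration and no restriction on the defects. We prove a rigidity estimate for the lattice strain, which is defined only up to the point group. We use it to show that, in the surface scaling, the energy $\Gamma$-converges to an interfacial energy on polycrystals. For a small misorientation $\theta$ the limit density is $(E_0+o(1))\,\theta|\log\theta|$, and we compute $E_0$ from the potential. The results apply to pair potentials in the plane and to a three-body model of face-centred cubic crystals.
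\end{abstract}

\maketitle

\section{Introduction}

Read and Shockley \cite{RS} described the boundary between two grains with a small misorientation $\theta$ as a periodic array of dislocations, and found an energy $E_0\,\theta|\log\theta|$ per unit area to leading order. The variational theory of their formula rests on the rigidity estimate of \cite{FJM} and on its extensions to fields which are not gradients \cite{MSZ,CG}. Lauteri and Luckhaus \cite{LL} proved bounds of order $\theta|\log\theta|$ in a planar semi-discrete model, whose unknowns are a continuum strain with quantized circulation and a core region. Fortuna, Garroni and Spadaro \cite{FGS} obtained the $\Gamma$-limit of that model; see \cite{ST} for the upper bound on general planar lattices and \cite{CS} for semi-coherent interfaces. The constant $E_0$ was derived in \cite{GrT} in a reduced model of planar linear elasticity. The law was verified in \cite{GiT} for prescribed dislocation walls in a harmonic lattice.

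In all these works the crystal is part of the model. In a particle system it has to emerge from the interaction. Crystallization in the bulk is proved in \cite{Th,FT}. For planar short-range pair potentials, \cite{AFS} shows that low-energy clusters converge to sets of finite perimeter, and identifies their shape for sticky discs. Polycrystals were obtained from sticky discs in \cite{DNP}, and the full $\Gamma$-limit by Friedrich, Kreutz and Schmidt \cite{FKS}. Kreutz and Ziereis \cite{KZ1,KZ2} extended this to other interactions. These last results are the closest to ours. They concern rigid interactions, for which a lattice cannot be slightly strained at a small cost. Dislocations then have no elastic field, and the mechanism of \cite{RS} is absent.

In this paper we remove the assumption of rigid interactions. For $n\in\{2,3\}$ we consider
\begin{equation}\label{e:i1}
E_\eps(X)=\eps^{n-1}\sum_{x\in X}V(X,x),
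\end{equation}
where $X\subset\R^n$ is an arbitrary hard-core configuration of $O(\eps^{-n})$ points. The site energy $V\ge0$ has finite range, vanishes on the rigid copies of a lattice $\Lambda$, and grows quadratically near them. The basic example is the planar pair energy
\begin{equation}\label{e:i2}
\sum_{x\in X}V(X,x)=3\,\#X+\frac12\sum_{x\ne y}V_2(|x-y|),
\end{equation}
where $V_2$ has short range and a nondegenerate minimum $V_2(b_0)=-1$. A three-dimensional example is given in Appendix~\ref{app}.

We show in Theorem~\ref{t:gamma} that $E_\eps$ $\Gamma$-converges to
\begin{equation}\label{e:i3}
\mathcal E(U)=\int_{J_U}\Phi(U^+,U^-,\nu_U)\,d\Ha^{n-1},
\end{equation}
where $U$ is a pure jump function which records the orientation of the lattice and vanishes in the vacuum. Theorem~\ref{t:RS} identifies the behaviour of $\Phi$ at small angles, with the exact constant. For \eqref{e:i2} it reads
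\begin{equation}\label{e:i4}
\Phi=(1+o(1))\,\frac{b_0V_2''(b_0)}{6\pi}\cos\Big(\vartheta-\frac\pi6\Big)\,\theta|\log\theta|,
\end{equation}
where $\vartheta\in[0,\pi/3]$ is the angle between the normal to the boundary and a bond direction. We also obtain the surface-order term in the ground state energy of $N$ particles (Proposition~\ref{p:ground}).

Our starting point is the method by which Almi, Reggiani and Solombrino \cite{ARS} prove rigidity for incompatible fields with several wells. They select one well by the isoperimetric inequality and obtain a rough estimate. Then, developing an argument of \cite{MSZ}, they expand around the selected rotation. The rough estimate makes the quadratic remainder harmless, and what is left is a skew-symmetric field governed by the curl. For us the wells are the crystal and the vacuum, $K=SO(n)\cup\{0\}$. There is a new obstacle: the strain of a particle configuration is defined only up to the point group, and it has no continuous branch around a disclination. We prove in Theorem~\ref{t:rig} that on each ball there are nevertheless a branch $A$ and $F\in K$ with
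\begin{equation}\label{e:i5}
\Big(\fint_{B_\ell}|A-F|^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\Big(\frac{(\log\ell)^\kappa}{\ell^{n-1}}\int_{B_{10\ell}}e+\frac1\ell\Big),
\end{equation}
where $e$ is the energy density.

Estimate \eqref{e:i5} loses logarithms, whereas we need to gain one. It does, however, justify linearization in balls of energy at most $\ell^{n-2+\gamma}$. In such a ball we follow the net Burgers vector down the scales. At most points and scales it is carried by a single straight dislocation, so each frequency band of the strain contains the corresponding self-energy (Proposition~\ref{p:local}). A stopping argument along rapidly growing scales makes this estimate global (Proposition~\ref{p:global}). For the upper bound we glue two configurations by matching their particles after a random shift.

Several tools come from earlier work. Local lattice coordinates without a reference configuration appear in \cite{LM}, and we use an interpolation as in \cite{OT}. Lifting by averaging is an idea of \cite{DI}. The selection of scales without cancellation is in the spirit of \cite{CGM}, and the sampling of a random point and scale in that of \cite{HS}. The relaxed self-energy is the one of \cite{GLP} in the plane; see \cite{FG} for three dimensions.

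\subsection*{Outlook} We assume that the energy can be distributed among the sites so that the lattice minimizes each term. This is not known for the Lennard-Jones potential, which we do not cover. We do not treat multilattices, and we do not decide whether the minimizers of \eqref{e:i3} with given volume are single crystals.

\section{Notations and Preliminaries}

\subsection{Notations}
Throughout, $n\in\{2,3\}$ and $q:=n/(n-1)$. We follow \cite{AFP} for $BV$ functions and write $P(Z)$ for the perimeter of $Z$. Nonnegative functions are identified with measures. We fix a radial mollifier $0\le\eta\in C_c^\infty(B_1)$ and set $\eta_\ell:=\ell^{-n}\eta(\cdot/\ell)$. Constants $c,C$ depend only on the model unless a subscript is shown.

Curls and cross products act on the rows of a matrix. If $n=2$ we regard $\R^2$ as $e_3^\perp\subset\R^3$. A \emph{line direction} is a unit vector $\tau\in\R^3$, with $\tau=\pm e_3$ if $n=2$. We denote by $\lambda_\tau$ the restriction of $\Ha^{n-2}$ to $\R\tau\cap\R^n$.

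\subsection{The Particle Model}
Let $\Lambda\subset\R^n$ be a Bravais lattice with cell volume $1$, shortest distance $b_0$ and point group $G:=\{S\in SO(n):S\Lambda=\Lambda\}$. Fix $0<\rho<b_0<r$ with $\Lambda\cap\partial B_r=\emptyset$, and set $\mathcal N:=\Lambda\cap B_r\setminus\{0\}$. A \emph{configuration} is a set $X\subset\R^n$ whose points have mutual distance at least $\rho$. We denote by $D_s(X,x)$ the minimum between $1$ and the infimum of those $\delta$ for which
\[
X\cap B_s(x)\subset Y+B_\delta\quad\text{and}\quad Y\cap B_s(x)\subset X+B_\delta
\]
for some $Y=R\Lambda+z$ with $R\in SO(n)$. The site energy $V(X,x)=V((X-x)\cap B_r)$ satisfies:
\begin{enumerate}[label=(V\arabic*)]
\item $V$ is nonnegative, bounded and invariant under rotations;
\item the map $(v_a)_{a\in\mathcal N}\mapsto V(\{0\}\cup\{a+v_a:a\in\mathcal N\})$ vanishes at $0$ and is of class $C^2$ near $0$;
\item for every $s$ there is $C_s$ such that $D_s(X,x)^2\le C_s\sum_{y\in X\cap B_{C_s}(x)}V(X,y)$ for all $X$ and $x\in X$.
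\end{enumerate}
Let $H\ge0$ be the quadratic Taylor polynomial of the map in (V2). The Cauchy--Born form is
\[
\Qf(F):=H((Fa)_{a\in\mathcal N})=\tfrac12\mathbb CF:F.
\]
By (V1) it depends only on $\sym F$. By (V3), applied to $(I+tF)\Lambda$, it is positive definite on symmetric matrices. We set
\[
\Vm:=\sum_{x\in X}V(X,x)\delta_x,\qquad e:=\Vm*\exp(-|\cdot|),\qquad E_\eps(X;\omega):=\eps^{n-1}\Vm(\omega/\eps).
\]
Note that $e(z)\le\exp(|z-z'|)\,e(z')$.

\subsection{Preliminaries}
The following estimate is proved in \cite{MSZ} for $n=2$ and in \cite{CG} for $n\ge3$.

\begin{thm}\label{t:CG}
Let $B$ be a ball or a cube, and let $A\in L^q(B;\R^{n\times n})$ be such that $\curl A$ is a finite measure. Then there is $R\in SO(n)$ with
\[
\|A-R\|_{L^q(B)}\le C\big(\|\dist(A,SO(n))\|_{L^q(B)}+|\curl A|(B)\big).
\]
\end{thm}

We also use two facts on finite measures $\pi,\sigma\ge0$. For $t,s>0$ and $k\ge1$,
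\begin{equation}\label{e:max}
\pi\Big(\Big\{x:\sup_{s>0}\frac{\sigma(B_s(x))}{\pi(B_s(x))}>t\Big\}\Big)\le\frac Ct\sigma(\R^n),\qquad
\int\frac{\pi(B_{ks}(x))}{\pi(B_s(x))}\,d\pi(x)\le Ck^n\pi(\R^n).
\end{equation}
The first follows from the Besicovitch covering theorem. The second follows from Fubini's theorem, since the integral of $1/\pi(B_s(x))$ over a ball of radius $s/2$ is at most $1$.

\section{Rigidity Estimates for Particle Configurations}

\subsection{Branches of the Lattice Strain}
Fix a $G$-invariant function $0\le\chi\in C_c^\infty(\R^n)$ with $\sum_{a\in\Lambda}\chi(p-a)=1$ and $\sum_{a\in\Lambda}\chi(p-a)a=p$. One can take $1_\Upsilon*1_\Upsilon*\eta$, where $\Upsilon$ is the Voronoi cell. Fix $s_0$ much larger than $1+r+\operatorname{diam}\operatorname{supp}\chi$, and then $e_0>0$ small.

A cube of the unit grid with centre $z$ is \emph{defective} if $e(z)>e_0$. Otherwise it is \emph{crystalline} if $\dist(z,X)\le s_0$, and \emph{void} if not. For a crystalline cube, (V3) shows that in $B_{2s_0}(z)$ the set $X$ is the image of $\Lambda$ under a map $y$ which differs from a rigid motion by at most $C\sqrt{e(z)}$. In particular, crystalline and void cubes do not touch. The interpolation
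\[
\bar y(p):=\sum_a\chi(p-a)y(a)
\]
is $C\sqrt{e(z)}$-close in $C^2$ to the same rigid motion. We call its inverse $u$, defined on $B_{s_0}(z)$, a \emph{chart}. If $e_0$ is small, two labellings $y$ differ by a map $a\mapsto Sa+a_0$ with $S\in G$ and $a_0\in\Lambda$. Since $\chi$ is $G$-invariant, the same is true of the charts of one cube, or of two cubes which touch.

A \emph{branch} is a field $A$ which is the gradient of a chart on each crystalline cube and vanishes on the other cubes. Let $\Sigma$ be the union of the closed faces across which $A$ is discontinuous, and let $\bar e$ be the sum of $e$ and the area measure of $\Sigma$. With $K:=SO(n)\cup\{0\}$ we have
\begin{equation}\label{e:branch}
\dist(A,K)+|\nabla A|\le C\sqrt e\ \text{ off }\Sigma,\qquad|\curl A|\le C\Ha^{n-1}|_\Sigma,\qquad\oint_\Gamma A\in\Lambda
\end{equation}
for every closed curve $\Gamma$ avoiding $\Sigma$. Indeed, either $A=0$ on $\Gamma$, or a chart continued along $\Gamma$ comes back with the same gradient.

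Fix a smooth compactly supported map $\iota:\R^{n\times n}\to\R^d$ which vanishes near $0$ and is invariant under left multiplication by $G$. We require that near $SO(n)$ it is the projection onto $SO(n)$ followed by an embedding of $G\backslash SO(n)$ into $\R^d\setminus\{0\}$. The \emph{orientation field}
\[
U_X:=\iota(A)\in\mathcal M:=\iota(K)
\]
does not depend on the branch. It equals $\iota(R)$ for $X=R^T\Lambda$. Moving the grid changes $U_X$ only where $e\ge c$, and all our estimates are uniform in the position and orientation of the grid.

We first select the well, as in \cite{ARS}.

\begin{lem}\label{l:well}
Let $A$ be a branch on a ball or cube $B$ of diameter $s\ge1$. Then there is $F\in K$ with
\begin{equation}\label{e:well}
\Big(\fint_B|A-F|^q\Big)^{1/q}\le C\Big(\frac{\bar e(B)}{s^{n-1}}+\frac1s\Big).
\end{equation}
\end{lem}

\begin{proof}
The boundary of $\{A=0\}$ lies in $\Sigma$. By the relative isoperimetric inequality, one of the sets $B\cap\{A\ne0\}$ and $B\cap\{A=0\}$ has volume at most $C\bar e(B)^q$. In the first case take $F=0$. In the second apply Theorem~\ref{t:CG}, using $\dist(A,SO(n))\le C\sqrt e+C1_{\{A=0\}}$ and $(\fint e)^{1/2}\le s\fint e+1/s$.
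\end{proof}

\subsection{Rigidity in the Presence of Disclinations}
The area of $\Sigma$ is not controlled by the number of defective cubes, because $\Sigma$ has to span the disclination loops. We now bound it by the energy.

\begin{thm}\label{t:rig}
There is $\kappa>0$ with the following property. For every configuration and every ball $B_\ell(x)$ with $\ell\ge4$ there is a branch such that
\begin{equation}\label{e:lift}
\bar e(B_\ell(x))\le C(\log\ell)^\kappa\,e(B_{10\ell}(x)).
\end{equation}
In particular \eqref{e:i5} holds for some $F\in K$.
\end{thm}

\begin{proof}
Let $C_k\ge1$ be the least constant such that every open cube $Q$ made of unit cubes, of side $2^j$ with $j\le k$, carries a branch with $\bar e(Q)\le C_ke(Q)$. It is finite: if $e(Q)$ is small in terms of $k$, then the unit cubes in $Q$ are all void or all crystalline, and there is a continuous branch. We claim that for large $k$
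\begin{equation}\label{e:rec}
C_k\le C\,C_{k'+1},\qquad k':=\lceil9k/10\rceil.
\end{equation}
This gives $C_k\le Ck^\kappa$, and the theorem follows with Lemma~\ref{l:well}.

\noindent\textbf{Step 1.} \textit{Comparison of neighbouring branches.}
Let $Q$ have side $\ell=2^k$, and put $s:=2^{k'}$ and $\lambda:=C_{k'+1}$. Divide $Q$ into cubes $P$ of side $s$. For each pair $P,P'$ with a common face choose a cube $\hat P\subset Q$ of side $2s$ containing both. Take branches $A_P$ on $P$ and $\hat A$ on $\hat P$ as in the definition of $\lambda$. Let $F_P,\hat F\in K$ be given by Lemma~\ref{l:well}, and set
\[
\omega:=\lambda e(\hat P)s^{1-n}+s^{-1}.
\]
We estimate the area of the part of the common face on which $A_P\ne A_{P'}$. If $\omega$ exceeds a small constant $c_0$, the whole face has area at most $C\lambda e(\hat P)$. So let $\omega\le c_0$.

On $P$ we have $A_P=S\hat A$, where $S$ takes values in $G$ on the crystalline cubes and is zero elsewhere. The jump set of $S$ has area at most $2\lambda e(\hat P)$. By the isoperimetric and trace inequalities, $S$ equals a constant $S_P$ on more than half of $P$, and on $\partial P$ outside a set of area $C\lambda e(\hat P)$. Hence $|F_P-S_P\hat F|\le C\omega$, and likewise for $P'$. If $S_P=S_{P'}$, the two branches agree on the face outside an area $C\lambda e(\hat P)$. This is the case if $\hat F=0$, since then $S_P=S_{P'}=0$. Otherwise $S_P,S_{P'}\in G$.

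\noindent\textbf{Step 2.} \textit{Choice of the branches.}
Fix a fundamental domain $\mathcal F$ for the action of $G$ on $SO(n)$, with piecewise smooth boundary and with $I$ in its interior. Given $R_0\in SO(n)$, multiply each $A_P$ by an element of $G$ so that $F_P\in\mathcal FR_0\cup\{0\}$. Then $S_P\neq S_{P'}$ forces $\hat FR_0^T$ to lie within distance $C\omega$ of $G\,\partial\mathcal F$. For $R_0$ distributed by Haar measure this has probability at most $C\omega$. Summing over the faces, we find $R_0$ for which the resulting branch on $Q$ satisfies
\[
\bar e(Q)\le C\lambda e(Q)+C\ell^ns^{-2}.
\]
This proves \eqref{e:rec} if $\lambda e(Q)\ge\ell^ns^{-2}$.

In the opposite case $\omega\le2\ell^ns^{-n-1}$ for every pair. Along chains of at most $n\ell/s$ cubes we see that all the orbits $G\hat F$ are within $C\ell^{n+1}s^{-n-2}\le C\ell^{-1/2}$ of each other. Unless they are all zero, take for $R_0$ one of the matrices $\hat F$. Then $S_P=S_{P'}$ for every pair, and $\bar e(Q)\le C\lambda e(Q)$.
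\end{proof}

\subsection{Auxiliary Estimates for the Elastic Strain}
Let $\Pi:(\R^n)^{\mathcal N}\to\R^{n\times n}_{\rm sym}$ be the $H$-orthogonal projection onto the symmetric linear displacements. Thus $\Qf(\Pi v)\le H(v)$ and $\Pi((Fa)_a)=\sym F$.

\begin{lem}\label{l:w}
For every $\delta>0$ there is $\varsigma>0$ such that each configuration has a bounded symmetric matrix field $w$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Qf(w)\le Ce$, and $\int f\Qf(w)\le\int f\,d\Vm+\delta e(B_{2\ell})$ for $f=\eta(\cdot/\ell)$ and $\ell\ge1/\varsigma$.
\item For every branch $A$ and every $R\in SO(n)$ with $|R-I|\le\varsigma/2$,
\[
\Big|w(z)-\Pi\Big(\Big(\int_0^1(A(z+tR^Ta)R^T-I)a\,dt\Big)_a\Big)\Big|\le C_\delta\int_{B_{s_0}(z)}|A-R|^q+C_\delta\bar e(B_{s_0}(z)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $z$ lies in a crystalline cube, that $e(z)\le\varsigma$, and that a chart satisfies $|\nabla u(z)-I|\le\varsigma$. Let $p:=u(z)$, let $R_z$ be the rotation nearest to $\nabla u(z)$, and define
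\[
w(z):=\Pi\big((a-R_z(\bar y(p+a)-\bar y(p)))_a\big).
\]
At all other points put $w=0$. The argument of $\Pi$ is the average, with weights $\chi(p-a')$, of the vectors $v^{a'}:=(a-R_z(y(a'+a)-y(a')))_a$, and $|v^{a'}|^2\le Ce(z)$. Convexity of $H$, (V1) and (V2) give
\[
\Qf(w(z))\le\sum_{a'}\chi(u(z)-a')V(X,y(a'))+o(1)e(z)\qquad\text{as }\varsigma\to0.
\]
For a fixed particle, the weight $\chi(u(z)-a')$ has integral at most $1+o(1)$ and support of bounded diameter. This proves (i).

In (ii) we may assume that the right-hand side is small, as the left-hand side is bounded. Then $\Sigma$ does not meet $B_{s_0/2}(z)$. On this ball $|A-R|+|\nabla A|\le m$, where $m^2$ is bounded by the right-hand side; here we use \eqref{e:branch} and $q\le2$. In particular $w(z)$ is given by the formula above with $\nabla u=A$. Now
\[
\bar y(p+a)-\bar y(p)=\int_0^1A^{-1}(\bar y(p+ta))a\,dt,\qquad|\bar y(p+ta)-z-tR^Ta|\le Cm.
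\]
Moreover $RA^{-1}=I-(AR^T-I)+O(m^2)$, and $R_zR^T-I$ is skew-symmetric up to $O(m^2)$. Since $\Pi$ annihilates skew-symmetric displacements, (ii) follows.
\end{proof}

\section{Logarithmic Estimates for the Orientation Field}

\subsection{The Self-Energy}
For $b\in\R^n$ and a line direction $\tau$, the classical self-energy (see \cite{BBS}) is
\begin{equation}\label{e:psi}
\psi(b,\tau):=\frac1{4\pi^2}\int_{\{k\in\tau^\perp,\ |k|=1\}}\min_{a\in\R^n}\Qf\big(b\otimes(\tau\times k)+a\otimes k\big)\,d\Ha^1(k).
\end{equation}
It is continuous, and quadratic and positive definite in $b$. Let $\xi_{b,\tau}$ be the field, invariant along $\tau$, whose Fourier transform on $\tau^\perp$ is $(i|k|)^{-1}$ times the minimizing matrix at $k/|k|$. It is $(-1)$-homogeneous and smooth off $\R\tau$, and
\begin{equation}\label{e:xi}
\curl\xi_{b,\tau}=b\otimes\tau\,\lambda_\tau,\qquad\operatorname{div}\mathbb C\xi_{b,\tau}=0,\qquad\int_{\{x\in\tau^\perp,\ |x|=1\}}\Qf(\xi_{b,\tau})\,d\Ha^1=\psi(b,\tau).
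\end{equation}
The last identity holds because the planar Fourier transform multiplies each angular mode of a $(-1)$-homogeneous function by a number of modulus $2\pi$. The relaxed self-energy is the norm
\begin{equation}\label{e:g}
g(\alpha):=\inf\Big\{\sum_it_i\psi(b_i,\tau_i):\ \alpha=\sum_it_i\,b_i\otimes\tau_i,\ t_i\ge0,\ b_i\in\Lambda\Big\}.
\end{equation}
Fix a radial $\varphi\in C_c^\infty(B_1)$ with $\int_0^\infty|\hat\varphi(t)|^2\,dt/t=1$, and set $\varphi_s:=s^{-n}\varphi(\cdot/s)$. By Plancherel's theorem,
\begin{equation}\label{e:LP}
\int_0^\infty\!\!\int\Qf(w*\varphi_s)\,dx\,\frac{ds}s=\int\Qf(w)\,dx.
\end{equation}

\begin{lem}\label{l:band}
For every $\delta>0$ there is $k\ge1$ with the following property. If $\curl\xi_j\to b\otimes\tau\,\lambda_\tau$ and $w_j-\sym\xi_j\to0$ as distributions on $B_{k+2}$, then
\[
\liminf_j\int_{B_k}\Qf(w_j*\varphi)\ge(1-\delta)(2k)^{n-2}\psi(b,\tau).
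\]
\end{lem}

\begin{proof}
We may take $|b|=1$. Let $\bar\xi:=\xi_{b,\tau}*\varphi$, so that $\int_{\tau^\perp}\Qf(\bar\xi)=\psi(b,\tau)$. The stress $\mathbb C\bar\xi$ is symmetric and divergence free. It is therefore a limit in $L^2(\tau^\perp)$ of stresses $\operatorname{cof}\nabla^2\Theta$ if $n=2$, or $\curl(\curl\Theta)^T$ with $\Theta$ symmetric if $n=3$, where $\Theta\in C_c^\infty(\tau^\perp)$. To see this, restrict the Fourier transform to an annulus, invert the symbol, and truncate the resulting potential.

If $n=3$, we also cut off $\Theta$ in the direction $\tau$ at a bounded distance from $\partial B_k$, which causes an error independent of $k$. For large $k$ we obtain a symmetric $\sigma$, equal to the curl of a field in $C_c^\infty(B_k)$, with
\[
\int\sigma:\bar\xi-\tfrac12\mathbb C^{-1}\sigma:\sigma=\int_{B_k}\Qf(\bar\xi)-\Qf(\bar\xi-\mathbb C^{-1}\sigma)\ge(1-\delta)(2k)^{n-2}\psi(b,\tau).
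\]
By compactness, $k$ can be taken independent of $(b,\tau)$. Finally, $\Qf(w_j*\varphi)\ge\sigma:(w_j*\varphi)-\frac12\mathbb C^{-1}\sigma:\sigma$, and the hypotheses give $\int\sigma:(w_j*\varphi)\to\int\sigma:\bar\xi$.
\end{proof}

\subsection{The Local Estimate}

\begin{prop}\label{p:local}
For every $\delta>0$ there is $\gamma>0$ with the following property. Let $\ell\ge1/\gamma$ and $E:=e(B_{20\ell})\le\ell^{n-2+\gamma}$. Let $A$ be a branch on $B_{2\ell}$ as in Theorem~\ref{t:rig}, with $\fint_{B_{2\ell}}|A-I|\le\gamma$. Then $\mu:=\curl A$ and $f:=\eta(\cdot/\ell)$ satisfy
\begin{equation}\label{e:local}
g\Big(\int f\,d\mu\Big)\log\ell\le\int f\,d\Vm+\delta E.
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{e:local} fails along a sequence with $\gamma\to0$, whose index we omit. The measures $\mu$ and $\bar e$ are restricted to $B_{2\ell}$. Fix $\delta'\ll\delta$, and take $w$ and $k$ from Lemmas~\ref{l:w} and~\ref{l:band} with this parameter. Let $\tilde g:=(1-\delta')g+c\delta'|\cdot|\le g$, which is a strictly convex norm. Set
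\[
\Lg:=(\log\ell)^{\kappa+2},\qquad M:=2^{\lfloor\sqrt{\log\ell}\rfloor},\qquad T:=M^J\in(\ell/M^2,\ell/M]\quad\text{with }J\in\mathbb N.
\]
Then $T=\ell^{1-o(1)}$, and $\log\Lg$ is negligible compared with both $J$ and $\log M$.

\noindent\textbf{Step 1.} \textit{A measure carrying the net Burgers vector.}
Let $\mathcal D_0,\dots,\mathcal D_J$ be nested grids of half-open cubes of sides $t_i:=M^{J-i}$. Let $Y$ be the set of points which, for some $i$, lie within $t_i/\Lg^2$ of the boundary of a cube of $\mathcal D_i$. By averaging, we translate the grids so that $|\mu|(Y)\le CJ\Lg^{-2}|\mu|(B_{2\ell})$.

Put $\pi(Q):=\tilde g(\mu(Q))$ for the cubes $Q\in\mathcal D_0$ which meet $B_\ell$, and $\pi(Q):=0$ for the others. Divide the mass of each cube among its children $P$ in proportion to $\tilde g(\mu(P))$. In the last generation, spread it in proportion to $|\mu|$. By the triangle inequality $\pi(P)\le\tilde g(\mu(P))$ for all cubes, so $\pi\le C|\mu|$. Since $f$ oscillates by at most $C/M$ on the cubes of $\mathcal D_0$, \eqref{e:lift} gives
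\begin{equation}\label{e:top}
\tilde g\Big(\int f\,d\mu\Big)\le\int f\,d\pi+o(E/\log\ell).
\end{equation}
As \eqref{e:local} fails, the total mass $m$ of $\pi$ is at least $c\delta E/\log\ell$. Therefore
\begin{equation}\label{e:m}
\bar e(B_{2\ell})=o(\Lg)\,m,\qquad\pi(Y)=o(m),\qquad m\le\ell^{n-2+o(1)}.
\end{equation}
For $\pi$-a.e.\ $x$ let $Q_i(x)\in\mathcal D_i$ be the cube containing $x$, and write
\[
\mu(Q_i(x))=\varrho_i(x)\,p_i(x)\,\pi(Q_i(x)),\qquad\varrho_i>0,\quad\tilde g(p_i)=1.
\]
By construction $1=\varrho_0\le\varrho_1\le\cdots$, and $\varrho_{i+1}$ is constant on each cube of $\mathcal D_i$. On such a cube the $\pi$-average of $p_{i+1}$ is $(\varrho_i/\varrho_{i+1})p_i$. Moreover $\int\varrho_J\,d\pi\le\Lg m$.

Choose $x$ at random with law $\pi/m$. Independently, choose $s\in(1,T)$ with $\log s$ uniformly distributed, and define $i$ by $t_{i+1}\le s<t_i$. By Jensen's inequality, $\mathbb E\log(\varrho_{i+1}/\varrho_i)\le J^{-1}\log\Lg\to0$. Strict convexity then yields $\mathbb E|p_{i+1}-p_i|\to0$. By \eqref{e:m} and \eqref{e:max}, the following hold with probability tending to one:
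\begin{enumerate}[label=(\alph*)]
\item $s\ge\Lg^3t_{i+1}$ and $B_{\Lg s}(x)\subset Q_i(x)$;
\item $\bar e(B_t(x))\le\Lg\,\pi(B_t(x))$ and $\int_{B_t(x)}|p_{i+1}-p_i|\,d\pi\le o(1)\pi(B_t(x))$ for all $t>0$.
\end{enumerate}
Write $\varrho:=\varrho_{i+1}(x)\ge1$ and $p:=p_i(x)$. Fix $k'\ge1$, and let $\zeta$ be supported in $B_{k's}(x)$ with $|\zeta|\le1$ and $|\nabla\zeta|\le\Lg^{3/2}/s$. On each cube of $\mathcal D_{i+1}$ it oscillates by at most $C\Lg^{-3/2}$. Hence (a) and (b) imply
\begin{equation}\label{e:polar}
\Big|\int\zeta\,d\mu-\varrho\,p\int\zeta\,d\pi\Big|\le o(1)\,\varrho\,\pi(B_{2k's}(x)).
\end{equation}

\noindent\textbf{Step 2.} \textit{Typical blow-ups are straight dislocations.}
By \eqref{e:max}, the random measures $\pi_{x,s}:=\pi(x+s\,\cdot)/\pi(B_s(x))$ are bounded in probability on every ball. Consider a sequence of pairs $(x,s)$ satisfying (a) and (b), with $\pi_{x,s}\overset*\rightharpoonup\bar\pi$ and $p\to\bar p$. If $n=3$, then $\bar p\,\bar\pi$ is divergence free by \eqref{e:polar}. So $\bar\pi$ is invariant under translations along each row of $\bar p\ne0$. It follows that $\bar\pi$ does not charge spheres and that $\bar\pi(B_t)/t$ is nondecreasing. This ratio is constant only if $\bar\pi$ is carried by one line through the origin.

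Set
\[
h(x,s):=\log\big(s^{2-n}\pi(B_s(x))\big),\qquad\Delta(x,s):=h(x,2s)-h(x,s)\ge-\log2.
\]
We have just shown that the negative part of $\Delta$ tends to zero in probability, hence in mean. For $n=2$ it vanishes identically. On the other hand,
\begin{equation}\label{e:tele}
\int_t^T\Delta(x,s)\frac{ds}s=\int_T^{2T}h(x,s)\frac{ds}s-\int_t^{2t}h(x,s)\frac{ds}s.
\end{equation}
For $s\ge T$ we have $h\le o(\log\ell)$ by \eqref{e:m}. The support of $\pi$ lies in at most $\Lg m$ unit faces, so $\int d\pi(x)/\pi(B_1(x))\le C\Lg m$. By Jensen's inequality, the $\pi$-average of $-h(\cdot,s)$ is then at most $\log(C\Lg)$ for $1\le s\le2$. Thus \eqref{e:tele} with $t=1$ gives $\mathbb E\Delta\le o(1)$, and so $\mathbb E|\Delta|\to0$.

Using \eqref{e:tele} again, we get $\sup_{t\ge1}h(x,t)\le o(\log\ell)$ in probability. Since $\log s/\log\ell$ is asymptotically uniform on $(0,1)$, with probability tending to one we also have:
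\begin{enumerate}[label=(\alph*),start=3]
\item $h(x,2^js)-h(x,s)=o(1)$ for each fixed $j\in\Z$;
\item $\bar e(B_t(x))\le t^{n-2+o(1)}$ for all $t\ge s$.
\end{enumerate}
We choose sets of \emph{typical} pairs, of probability tending to one, on which (a)--(d) hold uniformly. By (c), every sequence of typical pairs has a subsequence along which
\begin{equation}\label{e:line}
\pi_{x,s}\overset*\rightharpoonup2^{2-n}\lambda_\tau,\qquad p\to\bar b\otimes\tau,\qquad\tilde g(\bar b\otimes\tau)=1.
\end{equation}

\noindent\textbf{Step 3.} \textit{Linearization and quantization.}
We work along such a subsequence. By (d), Lemma~\ref{l:well} applies on $B_t(x)$, for $s\le t\le\ell/2$, with error $t^{-1+o(1)}$. Summing over dyadic radii, we see that all the resulting matrices $F$ tend to $I$. Let $R$ be the one for $t=(k+3)s$, and set
\[
\xi(y):=s\big(A(x+sR^Ty)R^T-I\big),\qquad\hat w(y):=s\,w(x+sR^Ty),\qquad N:=\frac{\varrho\,\pi(B_s(x))}{(2s)^{n-2}}.
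\]
Then $\|\xi\|_{L^q(B_{k+3})}\le s^{o(1)}$. By Lemma~\ref{l:w}(ii), the integral of $\hat w-\sym\xi$ against a fixed test function on $B_{k+2}$ is bounded by a multiple of
\[
s^{-1}\|\xi\|_{L^1}+s^{1-q}\|\xi\|_{L^q}^q+s^{1-n}\bar e(B_{(k+3)s}(x))\longrightarrow0.
\]
By \eqref{e:polar} and \eqref{e:line}, $\curl\xi/N\to\bar b\otimes\tau\,\lambda_\tau$ as distributions.

Let $\Gamma$ be the unit circle in $\tau^\perp$, and put $\beta(y):=\oint_{y+\Gamma}\xi$ for $|y|<1/2$. By Stokes' theorem, $\beta/N\to\bar b$ as distributions. The derivative $D\beta$ is the convolution of $\curl\xi$ with a fixed finite measure on $\Gamma$. By (b) its mass is at most $C\Lg N$, so mollifying at scale $\Lg^{-5/4}$ changes $\beta$ by $o(N)$ in $L^1$. After this mollification the mass is at most $CN$, by \eqref{e:polar}. Compactness in $BV$ shows that $\beta/N\to\bar b$ in $L^1_{\rm loc}$.

By (d), the set of those $y$ for which $y+\Gamma$ meets the rescaled $\Sigma$ has measure at most $s^{-1+o(1)}$. Hence \eqref{e:branch} provides $b\in\Lambda$ with $b/N\to\bar b$. From $\psi(b,\tau)\ge\tilde g(b\otimes\tau)$ we deduce
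\[
\liminf N\psi(\bar b,\tau)\ge1.
\]
In particular $N$ stays away from zero, and Lemma~\ref{l:band} applies to $\xi/N$ and $\hat w/N$. It gives
\[
\int_{B_{ks}(x)}\Qf(w*\varphi_s)\ge(1-\delta'-o(1))(2ks)^{n-2}N.
\]
The sequence of typical pairs was arbitrary. Recalling \eqref{e:line} and $\varrho\ge1$, we conclude that eventually all typical pairs satisfy
\begin{equation}\label{e:typ}
\int_{B_{ks}(x)}\Qf(w*\varphi_s)\ge(1-2\delta')\pi(B_{ks}(x)),\qquad\sup_{y\in B_{ks}(x)}\pi(B_{ks}(y))\le(1+\delta')\pi(B_{ks}(x)).
\end{equation}

\noindent\textbf{Step 4.} \textit{Conclusion.}
Fix $s$ and $Q\in\mathcal D_0$, and let $\mathcal T$ be the set of those $x\in Q$ for which $(x,s)$ is typical. By (a) we may replace $w$ by $w1_Q$ in \eqref{e:typ}. Divide the first inequality by $\pi(B_{ks}(x))$ and integrate over $\mathcal T$. Fubini's theorem and the second inequality give
\[
(1-2\delta')\pi(\mathcal T)\le(1+\delta')\int\Qf((w1_Q)*\varphi_s).
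\]
We integrate with respect to $ds/s$, use \eqref{e:LP} and Lemma~\ref{l:w}(i), and sum over $Q$. This gives $m\log T\le CE$. Summing instead with the weights $\inf_Qf$ gives
\[
(1-2\delta')\Big(\int f\,d\pi-o(m)\Big)\log T\le(1+\delta')\Big(\int f\,d\Vm+\delta'E\Big).
\]
Since $\int f\,d\Vm\le CE$, these bounds and \eqref{e:top} imply \eqref{e:local} when $\delta'$ is small. This is a contradiction.
\end{proof}

We now express the estimate in terms of $U=U_X$, so that no branch appears. Put $U_\ell:=U*\eta_\ell$ and $e_\ell(x):=\fint_{B_{20\ell}(x)}e$. Let $\jmath:\R^d\to\R^{n\times n}_{\rm skew}$ be a linear left inverse of $D\iota(I)$ on skew-symmetric matrices. We define a seminorm on $\R^{d\times n}$ by $\mathcal G(\nabla U):=g(\curl(\jmath U))$.

\begin{lem}\label{l:grad}
For every $\delta\in(0,1)$ there is $\gamma\in(0,1/10)$ with the following property. If $\ell\ge1/\gamma$ and $e(B_{20\ell}(x))\le\ell^{n-2+\gamma}$, then at the point $x$
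\begin{align}
|\nabla U_\ell|&\le\frac{Ce_\ell}{\log\ell}+\frac{\log^2\ell}{\ell^2},\label{e:g1}\\
\mathcal G(\nabla U_\ell)&\le\frac{\Vm*\eta_\ell+\delta e_\ell}{\log\ell}+\frac{\log^2\ell}{\ell^2}\qquad\text{if }|U_\ell(x)-\iota(I)|\le\gamma.\label{e:g2}
\end{align}
\end{lem}

\begin{proof}
For small $\gamma$, Theorem~\ref{t:rig} gives a branch with $\fint_{B_{2\ell}(x)}|A-F|^q\le\ell^{-1}$. If $F=0$, then $|U|\le C|A|^q$ yields $|\nabla U_\ell|\le C\ell^{-2}$. If $F=R\in SO(n)$, we expand around $R$:
\[
U=\iota(R)+D\iota(R)(A-R)+O(|A-R|^q),\qquad|\sym(AR^T-I)|\le C\sqrt e+C|A-R|^q.
\]
Thus $\nabla U_\ell=D\iota(R)\nabla(A*\eta_\ell)+O(\ell^{-2})$. Moreover, the derivatives of $A*\eta_\ell$ are tangent to $SO(n)$ at $R$ up to an error
\[
C\ell^{-1}\sqrt{e_\ell}+C\ell^{-2}\le o(1)\Big(\frac{e_\ell}{\log\ell}+\frac{\log^2\ell}{\ell^2}\Big)\qquad\text{as }\gamma\to0.
\]
The gradient of a skew-symmetric field is a linear function of its curl. Hence $|\nabla U_\ell|\le C|(\curl A)*\eta_\ell|$ up to this error. Proposition~\ref{p:local}, applied after rotating $X$ and the grid by $R$, gives \eqref{e:g1}.

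In \eqref{e:g2} we can multiply $A$ by an element of $G$ so that $R\to I$ as $\gamma\to0$. Then $\mathcal G(\nabla U_\ell)\le(1+o(1))\,g((\curl A)*\eta_\ell)$ up to the same error, and we apply Proposition~\ref{p:local} with $c\delta$ in place of $\delta$.
\end{proof}

\subsection{The Global Estimate}

\begin{prop}\label{p:global}
Let $\delta,\gamma$ be as in Lemma~\ref{l:grad}, and let $\ell_0$ be large in terms of $\delta$. Let $\omega'\Subset\omega$ be cubes, and suppose that $E_\eps(X_\eps;\omega)\le\mathsf E$, where $\mathsf E>0$. Then there are uniformly bounded $\tilde U_\eps\in SBV(\omega';\R^d)$ and sets $Z_\eps$ such that $\|\tilde U_\eps-U_{X_\eps}(\cdot/\eps)\|_{L^1(\omega')}+|Z_\eps|\to0$ and, for small $\eps$,
\begin{gather}
P(Z_\eps)\le C\mathsf E\ell_0^{1-\gamma},\qquad|D^j\tilde U_\eps|(\omega')\le C\mathsf E\ell_0^{-\gamma/20},\qquad\int_{\omega'\setminus Z_\eps}|\nabla\tilde U_\eps|\le\frac{C\mathsf E}{\log\ell_0},\label{e:G1}\\
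\int_{\{|\tilde U_\eps-\iota(I)|\le\gamma\}\setminus Z_\eps}\mathcal G(\nabla\tilde U_\eps)\le\frac{(1+C\delta)\mathsf E}{\log\ell_0}.\label{e:G2}
\end{gather}
\end{prop}

\begin{proof}
We work in the unscaled variables, with $L:=1/\eps$ and $E:=\mathsf EL^{n-1}$. Take $\omega'\Subset\omega''\Subset\omega$ and restrict $e$ to $L\omega''$, where its mass is at most $CE$. Put $\sigma:=\gamma/10$ and $\ell_{k+1}:=\ell_k^{1+\sigma}$. Let $k_*$ be the first index with $\ell_{k_*}\ge L^{3/4}$, so that $\ell_{k_*+1}\le L^{4/5}$.

\noindent\textbf{Step 1.} \textit{Construction.}
Let $Z_k$ be the set of those $x\in L\omega'$ for which $e(B_{20\ell_k}(x))>\ell_k^{n-2+\gamma}$. It is covered by at most $CE\ell_k^{2-n-\gamma}$ balls of radius $100\ell_k$. Let $Z$ be the union of these balls for $k=0$; it has the required volume and perimeter. The $\ell_{k+1}$-neighbourhood $N_k$ of $Z_k$ satisfies $|N_k|\le CE\ell_k^{2-7\sigma}$. Covering it by balls of radius $\ell_k$ and using \eqref{e:i5}, we get
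\[
\int_{N_k}|U_{\ell_k}-U_{\ell_{k-1}}|\le CE\ell_k(\log\ell_k)^\kappa.
\]
Set $\tilde U_0:=U_{\ell_0}$. For $k\ge1$ let $\tilde U_k:=\tilde U_{k-1}$ on $O_k:=\{\dist(\cdot,Z_k)<r_k\}$ and $\tilde U_k:=U_{\ell_k}$ elsewhere, with $r_k\in(0,\ell_{k+1})$ to be chosen. Summing the last estimate over the previous levels gives
\[
\int_{N_k}|\tilde U_{k-1}-U_{\ell_k}|\le CE\ell_k(\log\ell_k)^\kappa.
\]
By the coarea formula and averaging, we can choose $r_k$ so that
\begin{equation}\label{e:rk}
\int_{\partial O_k}|\tilde U_{k-1}-U_{\ell_k}|\,d\Ha^{n-1}+e\big(\partial O_k+B_{30\ell_k}\big)\le E\ell_k^{-\sigma/2}.
\end{equation}
Let $\tilde U:=\tilde U_{k_*}$. The bound on its jump part follows from \eqref{e:rk}. By \eqref{e:i5} at the scale $\ell_{k_*}$, we have $\|\tilde U-U\|_{L^1(L\omega')}=o(L^n)$.

\noindent\textbf{Step 2.} \textit{Estimate of the gradient.}
With $O_0:=Z$, the sets $D_k:=\bigcap_{k<j\le k_*}O_j\setminus O_k$ are disjoint and cover the complement of $Z$. On $D_k\cap L\omega'$ we have $\tilde U=U_{\ell_k}$, and Lemma~\ref{l:grad} applies there with $\ell=\ell_k$. For $k<k_*$ we have $|D_k|\le|N_{k+1}|\le CE\ell_k^{2-5\sigma}$. Hence the terms $\ell_k^{-2}\log^2\ell_k$ contribute at most $E\ell_0^{-\sigma}+o(L^{n-1})$ in total.

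Next, $1_{D_k}*\eta_{\ell_k}$ differs from $1_{D_k}$ only within distance $\ell_k$ of $\bigcup_{j\ge k}\partial O_j$. By \eqref{e:rk},
\[
\sum_k\int_{D_k\cap L\omega'}\Vm*\eta_{\ell_k}\le E+CE\sum_j(j+1)\ell_j^{-\sigma/2}+\int_Z(1_{D_0}*\eta_{\ell_0})\,d\Vm.
\]
The last term can be dropped: in this sum we may enlarge $D_0$ to $\bigcap_{j\ge1}O_j$, which is still disjoint from the other $D_k$ and whose boundary does not involve $Z$. The sum is therefore at most $(1+\delta)E$. In the same way $\sum_k\int_{D_k\cap L\omega'}e_{\ell_k}\le CE$. Now \eqref{e:G1} and \eqref{e:G2} follow from \eqref{e:g1} and \eqref{e:g2} by rescaling.
\end{proof}

\section{$\Gamma$-limit of the particle model}

\begin{defn}
We say that $X_\eps\to U$ in an open set $\omega$ if $U_{X_\eps}(\cdot/\eps)\to U$ in $L^1_{\rm loc}(\omega)$. A \emph{polycrystal} is a function $U\in SBV(\R^n;\mathcal M)$ with $\nabla U=0$ a.e.
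\end{defn}

For sequences of bounded energy this convergence does not depend on the grid, because the rescaled set $\{e\ge c\}$ has volume $O(\eps)$.

\subsection{Compactness}

\begin{prop}[Compactness]\label{p:comp}
If $E_\eps(X_\eps)+\eps^n\#X_\eps$ is bounded, then a subsequence converges to a polycrystal. Moreover, whenever $X_\eps\to U$ in a cube $\omega$, we have $|DU|(\omega)\le C\liminf E_\eps(X_\eps;\omega)$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{p:global} with $\delta=1/2$ and a fixed $\ell_0$. The functions $\tilde U_\eps1_{Z_\eps^c}$ have variation at most $C\mathsf E$ in $\omega'$. This gives compactness in $L^1_{\rm loc}$ and the bound on $|DU|$. The limit takes values in $\mathcal M$, and it is integrable since $|\{U_X\ne0\}|\le C\#X$.

Now let $\ell_0$ be arbitrarily large, and compose a component of $\tilde U_\eps1_{Z_\eps^c}$ with the unit-speed curve $t\mapsto\ell_0^{-1}\exp(i\ell_0t)$. By \eqref{e:G1}, the composition has variation at most $C\mathsf E/\log\ell_0$. By lower semicontinuity and the chain rule, the same bound holds for the diffuse part of $DU$. This part therefore vanishes.
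\end{proof}

\subsection{The Interfacial Energy}
For $U^\pm\in\mathcal M$ and a unit vector $\nu$, let $U^0$ be the function equal to $U^\pm$ on $\{\pm x\cdot\nu>0\}$. We define
\begin{equation}\label{e:Phi}
\Phi(U^+,U^-,\nu):=\inf\Big\{\liminf_jE_{\eps_j}(X_j;Q):\ \eps_j\to0,\ X_j\to U^0\text{ in }Q\Big\},
\end{equation}
where $Q$ also varies among the unit cubes centred at $0$ with a face normal to $\nu$. A diagonal argument shows that $\Phi$ is lower semicontinuous. By (V1) it is unchanged when the two lattices and $\nu$ are rotated together. It is bounded, as one sees from the configuration $X^0$ made of two perfect, or empty, half-crystals separated by a gap of width $2r$.

\begin{thm}[Read--Shockley formula]\label{t:RS}
Assume \textnormal{(V1)--(V3)}, and let $g$ be given by \eqref{e:g}. As $R\to I$ in $SO(n)$,
\[
\Phi(\iota(R),\iota(I),\nu)=(1+o(1))\;g\big(\nu\times(R-I)\big)\,\big|\log|R-I|\big|,
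\]
uniformly in $\nu$.
\end{thm}

\begin{proof}
Let $\theta:=|R-I|$. It suffices to consider sequences along which $(R-I)/\theta\to\Omega$ and $\nu\to\bar\nu$. The matrix $\Omega$ is skew-symmetric and nonzero, so $\alpha:=\bar\nu\times\Omega\ne0$. We have to show that $\Phi/(\theta|\log\theta|)\to g(\alpha)$. Fix $\delta>0$.

\noindent\textbf{Step 1.} \textit{Lower bound.}
Take a sequence in \eqref{e:Phi} with energy at most $\mathsf E$, where $\mathsf E>\Phi$ is arbitrary. Apply Proposition~\ref{p:global} with $\ell_0=1/\theta$, and put $v:=\tilde U_\eps-\iota(I)$. There are at least $c\gamma|\log\theta|$ dyadic numbers $t\in[\theta^{1-\gamma/4},\theta^{1-\gamma/2}]$. By \eqref{e:G1}, one of them satisfies
\[
\int_{\{t\le|v|<2t\}\setminus Z_\eps}|\nabla v|\le\frac{C\mathsf E}{\gamma|\log\theta|^2}.
\]
Let $\hat v:=1_{Z_\eps^c}\,\zeta(|v|/t)\,v$, where the cut-off $\zeta$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. By \eqref{e:G1} and \eqref{e:G2},
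\[
\int_{\omega'}\mathcal G(D\hat v)\le\mathsf E\Big(\frac{1+C\delta}{|\log\theta|}+\frac C{\gamma|\log\theta|^2}+C\theta^{\gamma/20}+Ct\theta^{\gamma-1}\Big)\le\frac{(1+C\delta)\mathsf E}{|\log\theta|}
\]
for small $\theta$. Since $t\gg\theta$, the functions $\hat v$ converge in $L^1$ to $U^0-\iota(I)$ as $\eps\to0$. We use lower semicontinuity, and let $\omega'\uparrow Q$ and $\mathsf E\downarrow\Phi$. This gives
\[
\mathcal G\big((\iota(R)-\iota(I))\otimes\nu\big)\,|\log\theta|\le(1+C\delta)\Phi.
\]
The lower bound follows, because $\jmath(\iota(R)-\iota(I))=R-I+O(\theta^2)$.

\noindent\textbf{Step 2.} \textit{A periodic network.}
Use coordinates in which $\bar\nu=e_n$. We construct a measure $\mu$, periodic along $\bar\nu^\perp$ and supported in a slab. In each period it consists of finitely many points ($n=2$) or segments ($n=3$) with Burgers vectors in $\Lambda$, and it is divergence free if $n=3$. Per unit area, its mean is within $C\delta$ of $\alpha$ and its self-energy $\int\psi\,d\Ha^{n-2}$ is at most $g(\alpha)+C\delta$.

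If $n=2$, approximate the weights $t_i$ in \eqref{e:g} by rationals, and place the corresponding numbers of distinct points in a period. Let $n=3$. For fixed $b_i\in\Lambda$, the constraint $\sum_i(z_i\cdot e_3)b_i=0$ is a rational linear condition on the vectors $z_i$. Since $\alpha e_3=0$, we find $z_i\in\mathbb Q^3$ such that $\alpha':=\sum_ib_i\otimes z_i$ satisfies
\[
\alpha'e_3=0,\qquad|\alpha'-\alpha|\le\delta,\qquad\sum_i|z_i|\,\psi(b_i,z_i/|z_i|)\le g(\alpha)+\delta.
\]
After splitting terms, there is an integer $m$ such that all $mz_i$ are primitive vectors of $\Z^3$. Take segments $[c_i,c_i+mz_i]$ with generic $c_i$ and Burgers vectors $b_i$, together with their translates by $\Z^2\times\{1,\dots,h\}$. They join into lines whose free ends are within a bounded distance of the top or the bottom. On each side, the signed Burgers vectors of the ends in one period add up to $\pm m\alpha'e_3=0$. So the lines can be closed by segments whose length and Burgers vectors are bounded independently of $h$. Dilating by the factor $mh$, with $h$ large, gives $\mu$.

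\noindent\textbf{Step 3.} \textit{The displacement.}
Let $\mathsf G$ be the fundamental solution of $-\Delta$. The kernel $\mathsf G-\mathsf G*\eta$ has compact support, and the periodic field
\[
\xi:=\curl\big((\mathsf G-\mathsf G*\eta)*\mu\big)+\int_{-\infty}^{x_n}(\mu*\eta)\times e_n
\]
satisfies $\curl\xi=\mu$. It vanishes below the slab. Above the slab it is the sum of a constant $F$ and the gradient of a periodic function, which we cut off. Since $e_n\times F$ is the mean of $\mu$, the matrices $F$ and $\Omega$ agree on $\bar\nu^\perp$ up to $C\delta$.

Near each point, or near the interior of each segment, $\xi$ differs from a translate of $\xi_{b,\tau}$ by the gradient of a single-valued function with at most logarithmic growth. We subtract the gradient of a cut-off of this function. Then $\xi$ equals the translate of $\xi_{b,\tau}$ near all of $\operatorname{supp}\mu$, except for pieces of arbitrarily small length. Near these pieces $|\xi|\le C_\delta/\dist(\cdot,\operatorname{supp}\mu)$ up to an $L^2$ function, with $C_\delta$ independent of the cut-off. The circulations of $\xi$ lie in $\Lambda$, so $\xi=\nabla v_0$ with $v_0$ valued in $\R^n/\Lambda$.

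Take rotations $S\to I$ with $S\nu=\bar\nu$, and a basis $b_1,\dots,b_n$ of $\Lambda$. On $\nu^\perp$ we can write $(R-I)/\theta-FS=\sum_jb_j\otimes a_j$, with $a_j\perp\nu$ and $|a_j|\le C\delta$. Let $\zeta(x\cdot\nu)$ be a fixed smooth step, linear near the value $1/2$, dilated so that it passes from $0$ to $1$ in a slab of thickness $1/\delta$ above the network. Define
\[
z_j:=1-\zeta+\zeta\exp(2\pi i\,a_j\cdot x),\qquad v(x):=v_0(Sx)+\sum_j\frac{b_j}{2\pi}\arg z_j+v_1(x\cdot\nu).
\]
We choose the smooth function $v_1$ so that $I+\theta\nabla v$ equals $I$ below, and $R$ above, a slab of thickness $C_\delta$.

Let $\varrho(x):=\min\{1,\dist(Sx,\operatorname{supp}\mu),|z_1|,\dots,|z_n|\}$. Then $|\nabla v|\le C_\delta/\varrho$ and $|\nabla^2v|\le C_\delta/\varrho^2$. Moreover
\[
|\nabla\arg z_j|\le C\delta/|z_j|,\qquad|z_j|\ge c\big(|\zeta-\tfrac12|+\dist(a_j\cdot x,\tfrac12+\Z)\big).
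\]
Together with \eqref{e:xi}, this gives the following bounds in the slab, on average per unit area and for small $\theta$:
\begin{equation}\label{e:means}
\int_{\{\varrho>\theta\}}\Qf(\nabla v)\le(g(\alpha)+C\delta)|\log\theta|,\qquad|\{\varrho<t\}|\le C_\delta t^2\quad(t>0).
\end{equation}

\noindent\textbf{Step 4.} \textit{The particles.}
For a large $k$ let
\[
X:=\{x:\ x+v(\theta x)\in\Lambda,\ \varrho(\theta x)\ge k\theta\}.
\]
Near each of its points, the map $x\mapsto x+v(\theta x)$ has gradient $I+O(1/k)$, so $X$ is a configuration. The site energy vanishes away from the slab, and it is bounded where $\varrho\le2k\theta$. At the remaining sites the neighbours are at $x+a-\theta\nabla v\,a+O(\theta^2/\varrho^2)$, $a\in\mathcal N$. By (V2), the site energy there is at most $\theta^2\Qf(\nabla v)+o(1)\theta^2\varrho^{-2}$ as $k\to\infty$, and the particle density is $1+O(1/k)$.

We use $X$ in \eqref{e:Phi}. By \eqref{e:means}, for $k$ large in terms of $\delta$,
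\[
\Phi\le(g(\alpha)+C\delta)\,\theta|\log\theta|+C_{\delta,k}\,\theta.
\]
This proves the upper bound.
\end{proof}

Let $h(t):=t(1+|\log t|)$ for $t\le1$ and $h(t):=1$ for $t\ge1$. This function is concave and nondecreasing. Theorem~\ref{t:RS}, Proposition~\ref{p:comp} and the boundedness of $\Phi$ give
\begin{equation}\label{e:h}
c\,h(|U^+-U^-|)\le\Phi(U^+,U^-,\nu)\le C\,h(|U^+-U^-|).
\end{equation}

\subsection{$\Gamma$-Convergence}

\begin{thm}\label{t:gamma}
Assume \textnormal{(V1)--(V3)}, let $\mathcal E$ be given by \eqref{e:i3} and \eqref{e:Phi}, and let $U$ be a polycrystal.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $X_\eps\to U$ in an open set $\omega$, then $\liminf_{\eps\to0}E_\eps(X_\eps;\omega)\ge\mathcal E(U;\omega)$, the integral \eqref{e:i3} over $J_U\cap\omega$.
\item There are finite configurations $X_\eps$ with $U_{X_\eps}(\cdot/\eps)\to U$ in $L^1(\R^n)$ and $E_\eps(X_\eps)\to\mathcal E(U)$.
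\end{enumerate}
\end{thm}

The proof of (ii) needs a way to join two configurations.

\begin{lem}\label{l:glue}
For $i=1,2$ let $\omega_i'\Subset\omega_i$ be bounded open sets, and let $X^i_\eps\to U$ in $\omega_i$ with bounded energy there. Then there are configurations $X_\eps$, equal to $X^2_\eps$ outside $\omega_1/\eps$, such that $X_\eps\to U$ in $\omega_1'\cup\omega_2'$ and
\[
E_\eps(X_\eps;\omega_1'\cup\omega_2')\le E_\eps(X_\eps^1;\omega_1)+E_\eps(X_\eps^2;\omega_2)+o(1).
\]
\end{lem}

\begin{proof}
Let $L:=1/\eps$ and $\mathsf d:=\dist(\cdot,L\omega_1')$, and fix a large $M$. Consider the misfit
\[
f:=\min\big\{1,\ |U_{X^1}-U_{X^2}|+\sqrt{e^1}+\sqrt{e^2}\big\}.
\]
Its integral is $o(L^n)$ on the dilate of any compact subset of $\omega_1\cap\omega_2$. By averaging, we find $t$ of order $L$ such that the layer $\{t<\mathsf d<t+4M\}$ lies well inside $L\omega_1$, and such that its part $\mathcal S$ within distance $M$ of $L\omega_2'$ satisfies
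\[
|\mathcal S|\le C'ML^{n-1},\qquad\int_{\mathcal S}f=o(L^{n-1}).
\]
Here $C'$ depends only on the sets.

Let $\zeta$ be a cut-off with $|\nabla\zeta|\le1/M$, equal to $0$ for $\mathsf d\le t+M$ and to $1$ for $\mathsf d\ge t+2M$. Choose $p$ uniformly at random in $B_1$, and let $m(x)$ be a point of $X^2$ nearest to $x+p$. Move each $x\in X^1$ with $\zeta(x)>0$ to $x+\zeta(x)(m(x)-x)$ if $|m(x)-x|\le s_0$, and delete it otherwise. Use the resulting points in $\{\mathsf d<t+3M\}$ and those of $X^2$ elsewhere. Finally, delete all points which have another one at distance less than $\rho$.

Fix $k\gg s_0$, independent of $M$. Consider a unit cube in $\mathcal S$ on which the mean $\bar f$ of $f$ is small. By (V3), in its $k$-neighbourhood $X^1$ and $X^2$ are either both empty, or both $C\bar f$-close to translates of one rotated lattice. In the second case $m$ acts there on the labels as a translation, unless $x+p$ is within $C\bar f$ of the boundary of a Voronoi cell. This exception has probability at most $C\bar f$.

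Outside the exception, the new configuration near the cube is empty or is a lattice whose bonds are perturbed by $C(\bar f+1/M)$. It coincides with $X^2$ near $\{\mathsf d=t+3M\}$. By (V2), its site energies are at most $C(\bar f+M^{-2})$. On all other cubes we use that $V$ is bounded. The expected additional energy is thus at most $C\int_{\mathcal S}f+C|\mathcal S|M^{-2}$. We choose $p$ accordingly, and let $M\to\infty$ slowly as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gamma}]
For (i) we use the blow-up method of \cite{FM}. Pass to a subsequence which attains the lower limit and along which the rescaled energy measures converge weakly* to $\lambda$. Let $x\in J_U\cap\omega$, and let $Q_t(x)$ be the closed cube of side $t$ with a face normal to $\nu_U(x)$. Rescaling these cubes and taking a diagonal sequence gives a competitor in \eqref{e:Phi}. Hence
\[
\liminf_{t\to0}t^{1-n}\lambda(Q_t(x))\ge\Phi(U^+(x),U^-(x),\nu_U(x)).
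\]
Since $J_U$ is rectifiable, (i) follows by differentiation of measures.

For (ii), let $E''(U;\omega)$ be the infimum of $\limsup_{\eps\to0}E_\eps(X_\eps;\omega)$ over all $X_\eps\to U$ in $\omega$. It is lower semicontinuous in $U$, and subadditive in the sense of Lemma~\ref{l:glue}. We may assume that $\mathcal E(U)<\infty$.

\noindent\textbf{Step 1.} \textit{Flat and polyhedral interfaces.}
Fix $\delta>0$, and glue an almost optimal sequence in \eqref{e:Phi} to $X^0$ near $\partial Q$. For arbitrarily large $T$ we get a configuration with energy at most $(\Phi+C\delta)T^{n-1}$ in $TQ$, which equals $X^0$ outside $(1-\delta)TQ$. Tile the plane $\nu^\perp$ with translates of this cube.

In the outer frame of each translate, the two half-crystals differ from those of $X^0$ by bounded translations. We remove these by a cut-off across the frame, deleting the particles next to the gap. The cost is at most $C_\delta T^{n-2}+C\delta T^{n-1}$ per cube. We extend by $X^0$ and use this one configuration for all $\eps$. Letting $T\to\infty$ and $\delta\to0$, we obtain
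\[
E''(U^0;\omega)\le\Phi\,\Ha^{n-1}(\bar\omega\cap\nu^\perp).
\]
If $U$ is polyhedral, then $E''(U;\omega)\le C\Ha^{n-1}(J_U\cap\bar\omega)$, by leaving gaps between the grains. We use this bound in a thin neighbourhood of the $(n-2)$-dimensional faces, and the previous one elsewhere. Subadditivity gives $E''(U;\omega')\le\mathcal E(U;\omega)$ for $\omega'\Subset\omega$.

\noindent\textbf{Step 2.} \textit{A rough bound.}
Sample a polycrystal $U$ on a randomly shifted grid of mesh $t$. The resulting polyhedral functions converge to $U$ in mean as $t\to0$. On almost every line, $U$ varies only by jumps. As $h$ is subadditive, slicing gives
\[
\frac1t\int_{\omega''}h(|U(x+te_i)-U(x)|)\,dx\le\int_{J_U\cap\omega}h(|U^+-U^-|)\,d\Ha^{n-1}
\]
for $\omega'\Subset\omega''\Subset\omega$ and small $t$. By \eqref{e:h}, the left-hand sides control the expected energy of the sampled function. Step 1 and lower semicontinuity yield $E''(U;\omega')\le C\mathcal E(U;\omega)$.

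\noindent\textbf{Step 3.} \textit{General polycrystals.}
Since $|\{U\ne0\}|<\infty$, we can multiply $U$ by the characteristic function of a suitable large ball at a small cost. So let $U$ have compact support. For $x\in J_U$, denote by $U^x$ the two-valued blow-up of $U$ and by $\Phi(x)>0$ its energy density. For $\Ha^{n-1}$-a.e.\ such $x$ there are arbitrarily small cubes $Q=Q_t(x)$ with $|DU|(\partial Q)=0$ and
\[
\Phi(x)t^{n-1}\le(1+\delta)\mathcal E(U;Q),\qquad\int_Q|U-U^x|+\int_{\partial Q}h(|U-U^x|)\,d\Ha^{n-1}\le\delta\,\mathcal E(U;Q).
\]
By the Vitali covering theorem, finitely many disjoint cubes of this kind carry all of $\mathcal E(U)$ up to $\delta$. Replace $U$ by $U^x$ in each of them, and call the result $U'$.

Apply Step 1 inside the cubes and Step 2 outside slightly smaller ones, and glue to the empty configuration outside a large ball. This gives a sequence converging to $U'$ whose upper limit of energies is at most $\mathcal E(U)+C\delta(1+\mathcal E(U))$. Since $U'\to U$ in $L^1$ as $\delta\to0$, a diagonal argument and (i) conclude the proof.
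\end{proof}

We end with a consequence for ground states. For \eqref{e:i2} it says that the least pair energy of $N$ particles is $-3N+(\mathfrak e+o(1))\sqrt N$.

\begin{prop}\label{p:ground}
Let $\mathfrak e$ be the infimum of $\mathcal E$ among polycrystals with $|\{U\ne0\}|=1$. Then $\mathfrak e>0$ and
\[
\lim_{N\to\infty}N^{-1/q}\inf_{\#X=N}\sum_{x\in X}V(X,x)=\mathfrak e.
\]
With $\eps=N^{-1/n}$, asymptotically minimizing configurations converge to a minimizer of $\mathcal E$, up to translations and subsequences.
\end{prop}

\begin{proof}
Positivity follows from \eqref{e:h} and the isoperimetric inequality. Counting particles with the partition of unity $\chi$ gives
\[
\big|\#X-|\{U_X\ne0\}|\big|\le C\int_{X+B_{2s_0}}\min\{1,\sqrt e\}\le C\big(\#X\cdot\Vm(\R^n)\big)^{1/2}.
\]
For the upper bound, take a recovery sequence for a polycrystal of volume $1-\delta$. The missing particles can be placed in a distant lattice cluster, at a cost $C\delta^{1/q}$.

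For the lower bound, the rescaled sets $S_\eps:=\{U_{X_\eps}(\cdot/\eps)\ne0\}$ have volume tending to $1$. Their perimeters are bounded, since each boundary face belongs to a defective cube. Every set $S$ satisfies $|S|\le C\sup_y|S\cap B_1(y)|^{1/n}(|S|+P(S))$. By concentration-compactness \cite{Li}, a subsequence of $S_\eps$ therefore splits into mutually diverging pieces with limit volumes $m_i$, where $\sum_im_i=1$. Proposition~\ref{p:comp}, Theorem~\ref{t:gamma}(i) and scaling give $\liminf E_\eps(X_\eps)\ge\mathfrak e\sum_im_i^{1/q}\ge\mathfrak e$. Equality requires a single piece, whose limit is a minimizer.
\end{proof}

\appendix
\section{}\label{app}

We verify (V1)--(V3) in two examples. Let $V_2:[\rho,\infty)\to\R$ be bounded, equal to zero on $[r,\infty)$ and of class $C^2$ near $b_0$, with
\[
V_2(b_0)=-1,\qquad V_2(t)\ge-1+c(t-b_0)^2\quad\text{for }\rho\le t<r.
\]
Two particles are called neighbours if their distance is less than $r$.

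For the triangular lattice assume $r\le1.15\,\rho$. Two neighbours of a particle then subtend an angle greater than $2\pi/7$, so there are at most six. We take $V(X,x):=3+\frac12\sum_{y\ne x}V_2(|x-y|)$, which gives \eqref{e:i2}.

For the face-centred cubic lattice, take $r/\rho$ so close to $1$ that there are at most twelve neighbours. This is possible by compactness, since the kissing number is twelve \cite{SW}. We take
\[
V(X,x):=6+\frac12\sum_{y\ne x}V_2(|x-y|)+\sum_{y\ne y'}V_3(\cos\angle yxy'),\qquad V_3(t):=(1+t)\,t^2\big(t^2-\tfrac14\big)^2,
\]
where $y,y'$ range over the neighbours of $x$.

In both cases (V1) and (V2) are clear. For (V3), consider configurations containing $0$ whose energy in $B_j$ tends to zero as $j\to\infty$. In any local limit, each particle has exactly six, respectively twelve, others at distance $b_0$, and no further one at distance less than $r$. In the plane these form a regular hexagon. In space their cosines lie in $\{-1,0,\pm\frac12\}$. After scaling they are then twelve roots of an even integral lattice of rank at most three, so they form the root system $A_3$, a cuboctahedron.

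The hexagon or cuboctahedron of a particle determines those of its neighbours, so the limit is a rotation of $\Lambda$. Thus $D_s$ is small whenever the energy in a sufficiently large ball is small. The linear bound in (V3) then follows, because the energy controls the squared deviations of the bond lengths, and the triangles, tetrahedra and octahedra formed by the bonds are infinitesimally rigid.

Finally we derive \eqref{e:i4}. Summing over the three bond directions of the triangular lattice gives
\[
\Qf(F)=\frac{\sqrt3}4V_2''(b_0)\Big(|\sym F|^2+\frac12(\operatorname{tr}F)^2\Big),\qquad\psi(b,\pm e_3)=\frac{V_2''(b_0)}{4\sqrt3\,\pi}|b|^2.
\]
Since $i^2+ij+j^2\ge i+j$ for integers $i,j\ge0$, only the six shortest Burgers vectors matter in \eqref{e:g}. Hence $g$ is $b_0V_2''(b_0)/(4\sqrt3\,\pi)$ times the norm whose unit ball is the hexagon spanned by the unit bond directions. For the rotation by an angle $\theta$ we have $\nu\times(R-I)=\pm\theta\,\nu\otimes e_3+O(\theta^2)$. The hexagonal norm of $\nu$ is $\frac2{\sqrt3}\cos(\vartheta-\frac\pi6)$, and \eqref{e:i4} follows from Theorem~\ref{t:RS}.

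\end{document}
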